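\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem*{claim}{Claim}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\edge}{\operatorname{\mathsf e}}
\renewcommand{\subset}{\subseteq}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\ceil{\lceil}{\rceil}

\begin{document}
\title[Prescribed girth and $3$-colourable $F$-free subgraphs]{High-chromatic graphs of prescribed girth whose $F$-free subgraphs are $3$-colourable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kohlmeyer and Kruer recently answered a question of Erd\H os and Hajnal by constructing graphs of unbounded chromatic number in which every $C_4$-free subgraph is $6$-colourable.
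Nguyen and Walczak lowered $6$ to $3$, and obtained the bound $t+1$ for $K_{s,t}$-free subgraphs.
All of these graphs have girth four.
We prove that for every bipartite graph $F$ containing a cycle, there are graphs of arbitrarily large chromatic number and odd girth that have the same girth as $F$ and whose $F$-free subgraphs are all $3$-colourable.
The number of colours, the girth, and the restriction to bipartite $F$ are all best possible.
\end{abstract}
\maketitle

\section{Introduction}

Graphs are finite, and they are simple unless we call them multigraphs.
The {\em girth} and the {\em odd girth} of a graph are the lengths of its shortest cycle and its shortest odd cycle.
We write $\chi(G)$ for the chromatic number of $G$, and call a graph {\em $F$-free} if none of its subgraphs is isomorphic to $F$.
After Erd\H os~\cite{Erd59} had shown that large girth is compatible with large chromatic number, Erd\H os and Hajnal (see~\cite{Erd69}) asked the case $h=3$ of the following question.

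\begin{problem}
\label{prob:eh}
Let $g>h\ge3$ and $k\ge1$.
Does every graph of girth at least $h$ and sufficiently large chromatic number have a subgraph of girth at least $g$ that is not $k$-colourable?
\end{problem}

The answer is positive for $k\le2$, by a theorem of Erd\H os and Hajnal~\cite[Theorem~7.7]{EH66} on long odd cycles, and for $(h,g)=(3,4)$, by a theorem of R\"odl~\cite{Rod77}.
Steiner~\cite{Ste26} proved more generally that sufficiently large chromatic number forces a subgraph whose odd girth and chromatic number both exceed any given bound.
This gives a positive answer whenever $h$ is odd and $g=h+1$.

The first negative answer is due to Kohlmeyer and Kruer~\cite{KK26}.
Building on a random graph of Janzer, Steiner, and Sudakov~\cite{JSS26}, they found graphs of unbounded chromatic number in which every $C_4$-free subgraph is $6$-colourable.
Nguyen and Walczak sharpened and extended this as follows; their main theorem is the case $s=t=2$.

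\begin{theorem}[{\cite[Theorems 1.3 and 1.5]{NW26}}]
\label{thm:nw}
Given $s\ge t\ge2$, there are triangle-free graphs of arbitrarily large chromatic number in which every $K_{s,t}$-free subgraph is $(t+1)$-colourable.
\end{theorem}

Two questions remain.
The first is whether the number of colours has to grow with the excluded bipartite graph.
The second is whether the phenomenon is special to girth four.
The graphs in \cite{KK26,NW26} are unions of large complete bipartite graphs, and the proofs depend on this, so they say nothing about Problem~\ref{prob:eh} for $h\ge5$.
We settle both questions with one construction.

\begin{theorem}
\label{thm:main}
Let $F$ be a bipartite graph containing a cycle.
For every $k\ge1$, there is a graph $G$ such that:
\begin{itemize}
\item $\chi(G)>k$;
\item $G$ has the same girth as $F$, and has odd girth greater than $k$; and
\item every $F$-free subgraph of $G$ is $3$-colourable.
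\end{itemize}
\end{theorem}

Thus `$t+1$' can be replaced by `$3$' in Theorem~\ref{thm:nw}, for all $s$ and $t$.
Theorem~\ref{thm:main} is optimal in three respects.
Two colours do not suffice, because long odd cycles are $F$-free.
The girth cannot be larger, because $G$ itself contains $F$ when $k\ge3$.
Finally, if $F$ is not bipartite, then by Steiner's theorem no bounded number of colours suffices.

We also obtain the complete answer to Problem~\ref{prob:eh}, whose case $h=3$ is \cite[Theorem~1.4]{NW26}.

\begin{theorem}
\label{thm:char}
The answer to Problem~\ref{prob:eh} is positive if and only if $k\le2$, or $h$ is odd and $g=h+1$.
\end{theorem}

Indeed, the positive cases were recalled above.
In every other case $k\ge3$ and there is an even $\ell$ with $h\le\ell<g$, so Theorem~\ref{thm:main} with $F=C_\ell$ gives a negative answer.

It remains to prove Theorem~\ref{thm:main}.
Joining the components of $F$ by bridges does not change its girth and only strengthens the theorem.
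So from now on, $F$ is a fixed connected bipartite graph with $t$ vertices and finite girth $g$, and we assume $k\ge g$.

\section{Key lemma}
\label{sec:key}

We begin with some notation.
Let $[n]:=\{1,\ldots,n\}$, and let $\abs G$ be the number of vertices of $G$.
When the graph is understood, $\edge(S)$ is the number of edges inside $S$, and $\edge(S,Z)$ is the number of edges between disjoint sets $S$ and $Z$.
Let $\ex(K,F)$ be the largest number of edges in an $F$-free subgraph of $K$.
A {\em bigraph} is a bipartite graph with a specified bipartition into {\em inputs} and {\em outputs}.

The graphs in \cite{KK26,NW26} are line digraphs: at each vertex of a base digraph, the incoming edges are joined to the outgoing edges by a complete bigraph.
Our key lemma provides a replacement for this complete bigraph.

\begin{theorem}
\label{thm:gadget}
For every integer $C\ge1$ and every $\eta\in(0,1)$, there are integers $m\ge\eta^{-4}$ and $R\ge1$, a bigraph $K$ with input set $I$ and output set $O=[C]\times\{\pm1\}^m\times[R]$, and a map $z\colon I\cup O\to\{\pm1\}^m$ sending each output to its middle coordinate, such that:
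\begin{enumerate}[label=\textup{(K\arabic*)}]
\item\label{K1} $K$ has girth at least $g$, and $\ex(K,F)\le t\abs I$;
\item\label{K2} for every edge $xy$, the vectors $z(x)$ and $z(y)$ agree in at most $\eta m$ coordinates;
\item\label{K3} for every $A\subset O$ with $\abs A\ge\eta\abs O$, all but at most $\eta\abs I$ inputs have a neighbour in $A$; and
\item\label{K4} $\abs O\le\eta\abs I$.
\end{enumerate}
\end{theorem}

We call $K$ a {\em gadget}, and the first coordinate of an output its {\em address}.
By \ref{K3}, in any colouring of $K$ a typical input sees every colour that is common among the outputs, as it would in a complete bigraph.
This will keep the chromatic number large.
An $F$-free subgraph behaves differently.
If each vertex $x$ receives the sign $z(x)_a$ for one random coordinate $a$, then by \ref{K1} and \ref{K2} a typical input sees only the sign opposite to its own in that subgraph.
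This is why the number of colours will not depend on $F$.

Sections \ref{sec:link} and~\ref{sec:three} derive Theorem~\ref{thm:main} from Theorem~\ref{thm:gadget}, which is then proved in Section~\ref{sec:gadget}.

\section{Linking the gadgets}
\label{sec:link}

We place the gadgets at the vertices of a random multipartite digraph whose parts shrink rapidly.
Such graphs go back to Pyber, R\"odl, and Szemer\'edi~\cite{PRS95}, and were used for colouring problems in \cite{JSS26,KK26}.
As in \cite[Section~5]{NW26} and in work of Davies, Hatzel, and Yepremyan~\cite{DHY26}, edges are allowed only along a triangle-free template.
Here the random edges must also nearly preserve the signs just described.
We arrange this by means of noise on a cube, much as in long-code tests (see H\aa stad~\cite{Has01}).

For $\rho\in[-1,1]$, a random pair $(y,y')$ of elements of $\{\pm1\}^n$ is {\em $\rho$-correlated} if $y$ is uniform and $y'$ arises from $y$ by flipping each coordinate independently with probability $(1-\rho)/2$.
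We need two standard facts.
The first follows from the Fourier expansion, and the second is a case of the two-function hypercontractive inequality.

\begin{lemma}[{see \cite[Sections 2.4 and 10.1]{OD14}}]
\label{lem:noise}
Let $(y,y')$ be $\rho$-correlated.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\phi\colon\{\pm1\}^n\to[-1,1]$ has mean zero, then $\abs{\E\,\phi(y)\phi(y')}\le\abs\rho$.
\item If $\rho\ge0$ and $f,h\colon\{\pm1\}^n\to[0,1]$ have means at most $\alpha$, then $\E\,f(y)h(y')\le\alpha^{2/(1+\rho)}$.
\end{enumerate}
\end{lemma}

\subsection{The random construction}

Let $T$ be a triangle-free graph with $\chi(T)>2^k$ and vertex set $[C]$.
Put $\eps:=4^{-k}/6$ and $\eta_1:=\eps^2/(100kC^2)$.
For $j=1,\ldots,C$ in turn, let $K_j$ be the gadget given by Theorem~\ref{thm:gadget} for $C$ and $\eta_j$, with the corresponding $I_j$, $O_j$, and $m_j$, and set
\begin{equation}
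\label{eq:param}
\Delta_j:=\max_{i\le j}\abs{K_i},\qquad
\gamma_j:=(384C^2\Delta_j^3)^{-32/\eta_j},\qquad
\eta_{j+1}:=\frac{\eta_j\gamma_j}{32000\,tC^2\Delta_j^{C+2}}.
\end{equation}
Both $\eta_j$ and $\gamma_j$ decrease with $j$.
Let $L:=\ceil{64/\eta_C}$; then $L>k\ge g$.

A {\em $j$-key} is a sequence $((s_1,a_1),\ldots,(s_n,a_n))$ of elements of $\{\pm1\}\times[m_j]$.
It is {\em balanced} if no value occurs more than $2n/m_j$ times among $a_1,\ldots,a_n$.
By the law of large numbers, we can fix $n$ so that for each $j\in[C]$, the proportion of unbalanced $j$-keys is at most $\eta_j$.
Lastly, let $M$ be a large multiple of $\prod_j\abs{I_j}(2m_j)^n$.
Asymptotic notation in this section refers to $M\to\infty$.

Take disjoint sets $V_1,\ldots,V_C$ of {\em nodes}, called {\em layers}, with $\abs{V_j}=M/\abs{I_j}$.
We write $V_{\le j}$, $V_{<j}$, and $V_{>j}$ for the corresponding unions of layers.
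Assign $j$-keys to the nodes of $V_j$ so that each key is used equally often, and give each node of $V_j$ its own copy of $K_j$.
If a node has key $((s_1,a_1),\ldots,(s_n,a_n))$, then its copy of $x\in V(K_j)$ receives the {\em word}
\[\bigl(s_1z(x)_{a_1},\ldots,s_nz(x)_{a_n}\bigr)\in\{\pm1\}^n.\]
For fixed $x$ and a uniformly random node of $V_j$, this word is uniform.
In particular, layer $j$ has $M$ inputs, and each word belongs to exactly $M/2^n$ of them.
Let $N_i:=\abs{V_i}\abs{O_i}/C$ be the number of outputs in layer $i$ with any given address.
By \ref{K4} and since $2^{m_i}\ge1/\eta_i$,
\begin{equation}
\label{eq:sizes}
M/\Delta_i\le N_i\le\eta_iM/C\qquad\text{and}\qquad\abs{V_i}\le\eta_iN_i.
\end{equation}
So there are at most $M$ nodes in total.

For each edge $ij$ of $T$ with $i<j$, and independently for each output in layer $i$ with address $j$, do the following.
Flip each coordinate of its word independently with probability $\eta_j$, and choose uniformly an input in layer $j$ that has the resulting word.
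The output and the chosen input form a {\em link}.
(The output keeps its original word.)
We also regard the link as a directed edge from the node of the output to the node of the input.
Since flipping preserves the uniform distribution,
\begin{equation}
\label{eq:load}
\text{the expected number of links at any given input is at most }\textstyle\sum_iN_i/M\le\eta_1.
\end{equation}

{\em Discard} every link that shares its input with another link, and every link that lies on a cycle of length at most $L$ in the undirected multigraph of all links (two parallel links count as a cycle).
The remaining links form an acyclic digraph $\Gamma$ on the nodes.
Its underlying graph has girth greater than $L$, and the nodes of $V_{\le j}$ have degree at most $\Delta_j$.

To obtain $G$, take the disjoint union of the gadgets of all nodes, identify the two ends of each remaining link, and delete all inputs that are in no remaining link.
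Thus $V(G)$ is the set of all outputs, and each edge $(u,v)$ of $\Gamma$ is a vertex of $G$ that serves as an output of $u$ and as an input of $v$.

\begin{lemma}
\label{lem:girth}
$G$ has girth at least $g$ and odd girth greater than $k$.
\end{lemma}

\begin{proof}
A cycle within one gadget is even and has length at least $g$.
On any other cycle, the vertices at which it passes from one gadget to another form a closed trail in the underlying graph of $\Gamma$, so there are more than $L$ of them.
This proves Lemma~\ref{lem:girth}.
\end{proof}

\begin{lemma}
\label{lem:links}
For large $M$, the following hold with probability at least $1/2$:
\begin{enumerate}[label=\textup{(\alph*)}]
\item for all $i<j$, at most $\eps N_i$ links from layer $i$ to layer $j$ are discarded; and
\item for all $j$, the Hamming distances between the words at the two ends of the links into layer $j$ sum to at most $\eta_jnM$.
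\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:load} and independence, the link from a given output shares its input with probability at most $\eta_1$.
By Markov's inequality, the probability that this happens to more than $\eps N_i/2$ links from layer $i$ to layer $j$, for some $i<j$, is at most $2C^2\eta_1/\eps\le1/50$.
Any $r$ distinct potential links are all present with probability at most $(2^n/M)^r$.
So the expected number of cycles of length $r$ formed by links is at most $M^r(\Delta_C^22^n/M)^r=O(1)$.
Hence, with probability $1-o(1)$, fewer than $\min_i\eps N_i/2$ links lie on cycles of length at most $L$.
Finally, the sum in (b) has expectation at most $\eta_jn\sum_iN_i\le\eta_1\eta_jnM$, so (b) fails with probability at most $C\eta_1\le1/100$.
This proves Lemma~\ref{lem:links}.
\end{proof}

\subsection{Large chromatic number}

The usual lower bound for line digraphs labels each vertex of the base by the set of colours on its outgoing edges \cite[Theorem~9]{HE72}.
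We do the same, but record only the common colours.

\begin{lemma}
\label{lem:chi}
The probability that Lemma~\ref{lem:links}\textup{(a)} holds and $\chi(G)\le k$ is $o(1)$.
\end{lemma}

\begin{proof}
Fix an edge $ij$ of $T$ with $i<j$.
For $U\subset V_i$ and a set $S$ of inputs in layer $j$, write $\mu(U):=\abs U/\abs{V_i}$ and $\mu(S):=\abs S/M$, and let $\lambda(U,S)$ be the number of links, discarded or not, from outputs of nodes in $U$ to $S$.

\begin{claim}
$\E\,\lambda(U,S)\ge(\mu(U)\mu(S)-\eps)N_i$.
\end{claim}

To see this, write the probability that an output with address $j$ and word $y$ is linked to $S$ as $\mu(S)+\phi(y)$.
Then $\phi$ has mean zero and $\abs\phi\le1$.
For $u\in V_i$ and $z\in\{\pm1\}^{m_i}$, let $y(u,z)$ be the word that the key of $u$ produces from $z$, and let $\psi(u)$ be the average of $\phi(y(u,z))$ over $z$.
For fixed $z,z'$ and uniform $u$, the pair $(y(u,z),y(u,z'))$ is $\rho$-correlated with $\rho=\langle z,z'\rangle/m_i$.
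So Lemma~\ref{lem:noise}(a) gives
\[\E_u\,\psi(u)^2\le\E_{z,z'}\abs{\langle z,z'\rangle}/m_i\le m_i^{-1/2},\]
and therefore $\E_u\abs{\psi(u)}\le m_i^{-1/4}\le\eps$.
The claim follows because
\[\E\,\lambda(U,S)=N_i\,\E_u\bigl[1_U(u)(\mu(S)+\psi(u))\bigr].\]

Given any map from the outputs in layer $j$ to $[k]$, let $P(v)$, for $v\in V_j$, be the set of colours used on at least $\eta_1\abs{O_j}$ outputs of $v$.
Given also $P\subset[k]$, consider the set of those inputs, at nodes $v\in V_j$ with $P(v)=P$, that have a neighbour of each colour of $P$ in their gadget.
Let $\mathcal S_j$ be the family of all sets arising in this way.
It does not depend on the links, and $\abs{\mathcal S_j}\le2^kk^{CN_j}$.
By \eqref{eq:param} and \eqref{eq:sizes}, $CN_j\le\eta_jM\le\eta_1M/\Delta_i\le\eta_1N_i$.
So the number of pairs $(U,S)$ with $U\subset V_i$ and $S\in\mathcal S_j$ is at most $2^k(2k)^{\eta_1N_i}\le2^ke^{\eps^2N_i}$.
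Each $\lambda(U,S)$ is a sum of at most $N_i$ independent indicators.
By the claim and Hoeffding's inequality, the bound
\begin{equation}
\label{eq:mix}
\lambda(U,S)\ge(\mu(U)\mu(S)-2\eps)N_i
\end{equation}
fails with probability at most $e^{-2\eps^2N_i}$.
Hence, with probability $1-o(1)$, it holds for all edges $ij$ of $T$ and all these pairs.

Assume this and Lemma~\ref{lem:links}(a), and suppose that $G$ has a $k$-colouring.
For each $j$, choose $P_j\subset[k]$ such that $U_j:=\{v\in V_j:P(v)=P_j\}$ has size at least $2^{-k}\abs{V_j}$.
As $\chi(T)>2^k$, some edge $ij$ of $T$ with $i<j$ has $P_i=P_j$.
Let $S\in\mathcal S_j$ be the set given by the colouring and $P_j$.
By \ref{K3}, $\mu(S)\ge2^{-k}(1-k\eta_1)$, and so $\mu(U_i)\mu(S)\ge5\eps$.
By \eqref{eq:mix}, at least $2\eps N_i$ links from $U_i$ to $S$ are not discarded.
Each of them is an output of a node $u\in U_i$ that is adjacent in $G$ to every colour of $P_j=P(u)$, so its own colour is not in $P(u)$.
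However, at most $k\eta_1CN_i\le\eps N_i$ outputs in layer $i$ have a colour outside the set $P(u)$ of their node.
This contradiction proves Lemma~\ref{lem:chi}.
\end{proof}

\subsection{Sparse sets of nodes}

In the next lemma it matters that $\gamma_j$ depends neither on $n$ nor on the later gadgets.
This is the purpose of the noise in the links.

\begin{lemma}[{cf.~\cite[Lemma~2.1]{JSS26} and \cite[Lemma~5.4]{NW26}}]
\label{lem:sparse}
With probability $1-o(1)$, for all $j\in[C]$, every $S\subset V_{\le j}$ with $\abs S\le\gamma_jM$ spans at most $\frac{17}{16}\abs S$ edges of $\Gamma$.
\end{lemma}

\begin{proof}
Fix $j$, and write $\Delta,\eta,\gamma$ for $\Delta_j,\eta_j,\gamma_j$.
For $u,v\in V_{\le j}$, let $p(u,v)$ be the expected number of links between $u$ and $v$.
By \eqref{eq:load}, $\sum_vp(u,v)\le\Delta$ for each $u$.

Let $S\subset V_{\le j}$ have size $s\le\gamma M$, and let $p(S)$ be the expected number of links inside $S$.
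For an edge $il$ of $T$ with $i<l\le j$, let $f(y)M/2^n$ be the number of outputs with address $l$ and word $y$ at nodes of $S\cap V_i$, and let $h(y)M/2^n$ be the number of inputs with word $y$ at nodes of $S\cap V_l$.
Then $f$ and $h$ take values in $[0,1]$ and have means at most $\Delta s/M\le1$.
The expected number of links from $S\cap V_i$ to $S\cap V_l$ is $M\,\E f(y)h(y')$ for a $(1-2\eta_l)$-correlated pair $(y,y')$.
Since $1/(1-\eta_l)\ge1+\eta$, Lemma~\ref{lem:noise}(b) yields
\begin{equation}
\label{eq:pS}
p(S)\le C^2M(\Delta s/M)^{1+\eta}\le C^2\Delta^2s(s/M)^\eta.
\end{equation}

If some set violates the lemma, then so does a connected set $S$.
It contains a cycle, so $s:=\abs S>L\ge64/\eta$, and it contains a spanning tree and $r:=\ceil{s/16}$ further links.
The probability that distinct potential links are all present is at most the product of their probabilities: the events are independent unless two of the links have the same output, and then they are incompatible.
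There are at most $4^s$ rooted plane trees with $s$ vertices.
For each of them, the sum over all embeddings into $V_{\le j}$ of the product of $p(u,v)$ over its edges is at most $M\Delta^{s-1}$.
The further links contribute a factor of at most $p(S)^r/r!\le(e\,p(S)/r)^r$.
By \eqref{eq:pS} and $s/16\le r\le s$, a connected violating set of size $s$ exists with probability at most
\begin{align*}
M(4\Delta)^s\bigl(48C^2\Delta^2(s/M)^\eta\bigr)^r
&\le M\bigl(192C^2\Delta^3(s/M)^{\eta/16}\bigr)^s\\
&\le M2^{-s}(s/M)^{\eta s/32}\le s^22^{-s}/M,
\end{align*}
where the second step uses $s/M\le\gamma$ and \eqref{eq:param}.
The sum over $s$ is $O(1/M)$.
This proves Lemma~\ref{lem:sparse}.
\end{proof}

\section{\texorpdfstring{$3$}{3}-Colourability}
\label{sec:three}

A suitable coordinate of the words will $2$-colour an $F$-free subgraph of $G$ apart from a few errors.
To repair them with one more colour, we need a $3$-colouring of a small subgraph of $\Gamma$ in which the sinks use only two colours.
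Throughout this section the colours are $-1$, $0$, and $1$.

\subsection{Colouring the nodes}

We start with an extension lemma.

\begin{lemma}
\label{lem:extend}
Let $Q$ be a graph whose vertex set is partitioned into $Z$ and $X$, and let $X_1,X_2\subset X$ be disjoint stable sets.
Assume that $\edge(S)+\edge(S,Z)<\frac98\abs S$ for every nonempty $S\subset X$.
Then every $3$-colouring of $Q[Z]$ extends to a $3$-colouring of $Q$ that avoids $-1$ on $X_1$ and avoids $0$ on $X_2$.
\end{lemma}

\begin{proof}
Suppose not, and let $S\subset X$ be minimal such that the given colouring has no such extension to $Q[Z\cup S]$.
Degrees refer to this subgraph.
By minimality, every vertex of $S$ has degree at least $2$, and those of degree $2$ lie in $X_1\cup X_2$.

There is no path $abc$ of three vertices of degree $2$ in $S$.
Otherwise $a,c$ lie in one of $X_1,X_2$ and $b$ lies in the other.
We could then colour $S\setminus\{a,b,c\}$, give $b$ the colour forbidden at $a$ and $c$, and colour $a$ and $c$, each of which has two allowed colours and only one further neighbour.

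Give $8$ units to each edge counted by $\edge(S)+\edge(S,Z)$.
An edge to $Z$ passes all of them to its end in $S$.
An edge inside $S$ with exactly one end of degree $2$ passes $5$ to that end and $3$ to the other.
Every other edge passes $4$ to each end.
A vertex of degree at least $3$ receives at least $9$ units, and a vertex of degree $2$ receives at least $4+5$ by the previous paragraph.
So $\edge(S)+\edge(S,Z)\ge\frac98\abs S$, a contradiction.
This proves Lemma~\ref{lem:extend}.
\end{proof}

In the next proof, the division into early layers, one middle layer, and negligible late layers follows \cite{JSS26,KK26}, and the use of triangle-freeness follows \cite[Section~5]{NW26}.
Since a node may now have many neighbours in one layer, we cannot rely on $2$-degeneracy.
Instead we take a closure with respect to edge density, in the manner of Hrushovski~\cite{Hru93}.

\begin{lemma}
\label{lem:base}
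Let $Q$ be a graph with a vertex partition $V_1,\ldots,V_C$ such that every edge joins $V_i$ to $V_j$ for some $ij\in E(T)$.
Let $s_1,\ldots,s_C>0$, and assume that for every $j\in[C]$:
\begin{itemize}
\item every vertex of $V_{\le j}$ has degree at most $\Delta_j$;
\item $\edge(S)\le\frac{17}{16}\abs S$ for every $S\subset V_{\le j}$ with $\abs S\le s_j$; and
\item at most $s_j/(4000\Delta_j^2)$ edges have an end in $V_{>j}$.
\end{itemize}
Call a vertex a {\em sink} if it has no neighbour in a later part.
Then $Q$ has a $3$-colouring in which no sink has colour $-1$.
\end{lemma}

\begin{proof}
The hypotheses pass to induced subgraphs, and sinks remain sinks.
Let $Q$ be a counterexample with fewest vertices; it has no isolated vertex.
The sinks form a stable set, so if $\abs Q\le s_C$ then Lemma~\ref{lem:extend} applies with $Z=X_2=\emptyset$.
Hence there is a least $j$ with $\abs Q>s_j$.
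By its minimality,
\begin{equation}
\label{eq:early}
\edge(S)\le\tfrac{17}{16}\abs S\quad\text{for all }S\subset V_{<j}.
\end{equation}
Write $s:=s_j$, $\Delta:=\Delta_j$, and $b:=s/(4000\Delta^2)$.

Let $Z_0$ consist of both ends of all edges meeting $V_{>j}$; then $V_{>j}\subset Z_0$ and $\abs{Z_0}\le2b$.
Among all $Z\supseteq Z_0$ with $\abs Z\le s$, choose one that maximises $\edge(Z)-\frac98\abs Z$ and, subject to this, is as large as possible.
Then
\[-\tfrac94b\le\edge(Z)-\tfrac98\abs Z\le\tfrac{17}{16}\abs Z+b-\tfrac98\abs Z,\]
so $\abs Z\le52b\le s/2<\abs Q$.
By minimality, $Q[Z]$ has a colouring of the required kind.

Every edge leaving $Z$ lies inside $V_{\le j}$, so there are at most $\Delta\abs Z$ such edges.
Let $Y$ be the set of vertices in $V_j\setminus Z$ with a neighbour in $Z$; then $\abs Y\le\Delta\abs Z$.
Let $W:=V_j\setminus(Y\cup Z)$ and $X:=V(Q)\setminus(W\cup Z)$, so that $X\subset V_{<j}\cup Y$.
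Let $X_1$ be the set of sinks in $X$, and let $X_2$ be the set of vertices in $X$ with a neighbour in $W$.
These sets are disjoint, and $X_2$ is stable because $T$ is triangle-free.

Let $S\subset X$ be nonempty.
If $\abs S\le s/2$, then $\abs{Z\cup S}\le s$, and the choice of $Z$ gives $\edge(S)+\edge(S,Z)<\frac98\abs S$.
If $\abs S>s/2$, then \eqref{eq:early} gives
\[\edge(S)+\edge(S,Z)\le\tfrac{17}{16}\abs S+\Delta\abs Y+\Delta\abs Z\le\tfrac{17}{16}\abs S+104\Delta^2b<\tfrac{17}{16}\abs S+\tfrac s{32}<\tfrac98\abs S.\]
So Lemma~\ref{lem:extend} extends the colouring of $Q[Z]$ to $Q[Z\cup X]$, avoiding $-1$ on $X_1$ and $0$ on $X_2$.
All neighbours of $W$ lie in $X_2$, so we can give colour $0$ to the whole of $W$.
This proves Lemma~\ref{lem:base}.
\end{proof}

\subsection{Colouring an \texorpdfstring{$F$}{F}-free subgraph}

As in \cite[Lemma~3.3]{NW26}, which extends \cite[Theorem~8]{HE72}, the colour of a node will be the colour missing from its outputs.

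\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Theorem~\ref{thm:gadget}]
By Lemmas \ref{lem:links}--\ref{lem:sparse}, we can fix $M$ and the links so that $\chi(G)>k$ and the conclusions of Lemmas \ref{lem:links} and~\ref{lem:sparse} hold.
It suffices to show that every $F$-free spanning subgraph $H$ of $G$ is $3$-colourable.
Indeed, $G$ then contains $F$, and Lemma~\ref{lem:girth} gives the assertions about girth.

If $x\in V(G)$ is an edge $(u,v)$ of $\Gamma$, its {\em successors} are its neighbours in $H$ among the outputs of $v$.
The other vertices have no successors.
Every edge of $H$ joins a vertex to one of its successors.
Choose $\omega\in[n]$ uniformly at random, and let the {\em sign} of an output be the $\omega$th coordinate of its word.
Call an edge of $\Gamma$ {\em bad} if it has the same sign as one of its successors.

If $(u,v)$ is bad and $v\in V_j$, then one of the following occurs.
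\begin{itemize}
\item The key of $v$ is unbalanced. There are at most $\eta_jM$ inputs at such nodes.
\item The words at the two ends of the link differ in coordinate $\omega$. By Lemma~\ref{lem:links}(b), the expected number of such links is at most $\eta_jM$.
\item The key of $v$ is balanced, and in the gadget of $v$ the input of the link lies on an edge of $H$ whose two words agree in coordinate $\omega$. By \ref{K1}, the gadgets in layer $j$ contain at most $tM$ edges of $H$. By \ref{K2}, each such edge at a node with balanced key has this property with probability at most $2\eta_j$.
\end{itemize}
So the expected number of bad edges with head in $V_j$ is at most $4t\eta_jM$.
By Markov's inequality, we can fix $\omega$ so that this number is at most $8Ct\eta_jM$ for every $j$.

Let $Q$ be the spanning subdigraph of $\Gamma$ formed by all directed paths whose last edge is bad.
A bad edge with head in $V_l$ is the last edge of at most $\Delta_{l-1}^C$ directed paths.
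By \eqref{eq:param}, the number of edges of $Q$ with head in $V_{>j}$ is therefore at most
\[\sum_{l>j}8Ct\eta_l\Delta_{l-1}^CM\le\sum_{l>j}\frac{\gamma_{l-1}M}{4000C\Delta_{l-1}^2}\le\frac{\gamma_jM}{4000\Delta_j^2}.\]
By Lemma~\ref{lem:sparse}, we may apply Lemma~\ref{lem:base} to the underlying graph of $Q$ with $s_j=\gamma_jM$.
We obtain a $3$-colouring $f$ of $Q$ with $f(v)\in\{0,1\}$ for every sink $v$ of $Q$.
The definition of $Q$ ensures that
\begin{equation}
\label{eq:closed}
\text{if $(u,v)\in E(\Gamma)\setminus E(Q)$, then $(u,v)$ is not bad and $v$ is a sink of $Q$.}
\end{equation}

We now colour $H$ so that no output of a node $u$ has colour $f(u)$.
First let $u$ be a sink of $Q$.
Give colour $-1$ to its outputs of sign $-1$, and colour $1-f(u)\in\{0,1\}$ to its outputs of sign $1$.
By \eqref{eq:closed}, the successors of such an output are outputs of a sink and have the opposite sign, so they have a different colour.

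Next let $x$ be an output of a node $u$ that is not a sink of $Q$.
\begin{itemize}
\item If $x$ is not an edge of $\Gamma$, give it any colour other than $f(u)$.
\item If $x=(u,v)\in E(Q)$, give it colour $f(v)$. This differs from $f(u)$ and is not used on any output of $v$.
\item If $x=(u,v)\in E(\Gamma)\setminus E(Q)$, then by \eqref{eq:closed} its successors are outputs of the sink $v$ and all have the same sign. So they use at most one colour, and we give $x$ a colour different from this one and from $f(u)$.
\end{itemize}
No vertex has the colour of one of its successors.
This proves Theorem~\ref{thm:main}.
\end{proof}

\section{Gadgets of prescribed girth}
\label{sec:gadget}

It remains to prove Theorem~\ref{thm:gadget}.
The main task is to achieve \ref{K1} while all inputs have a prescribed large degree.
When $g=4$, a very unbalanced complete bigraph does this, as in \cite[Lemma~3.2]{NW26}.
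For larger $g$ we need a density counterpart, for bipartite graphs, of the girth Ramsey theorem of Reiher and R\"odl~\cite{RR23}.
A density strengthening of that theorem is the subject of the recent preprint~\cite{Den26}, which also refers to graph products of groups.
We have not compared the two arguments, and we claim no priority for this step.
We prove in full the partite form that we need.

\subsection{Nilpotent groups}

The first lemma encodes a bigraph in a nilpotent group, together with all of its `dilates', without creating short cycles.
Its proof is in Appendix~\ref{sec:group}.

\begin{lemma}
\label{lem:group}
Let $B$ be a bigraph of girth at least $g$.
There are a nilpotent group $\Lambda$, generated by elements $x_e$ indexed by the inputs $e$ of $B$, and subgroups $A_w$ indexed by the outputs $w$ of $B$, such that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $x_e^p\ne x_f^p$ whenever $e\ne f$ and $p\ge1$;
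\item $x_e^pA_w=x_f^pA_w$ whenever $e,f$ are neighbours of $w$ and $p\ge1$; and
\item $a_1\cdots a_d\ne1$ whenever $1\le d<g/2$, $a_s\in A_{w_s}\setminus\{1\}$ for all $s\in[d]$, and $w_s\ne w_{s+1}$ for all $s<d$.
\end{enumerate}
\end{lemma}

Nilpotency lets us find a dilate in every dense set, by Leibman's extension of the multidimensional Szemer\'edi theorem.

\begin{theorem}[Leibman~\cite{Lei98}]
\label{thm:leibman}
Let $T_1,\ldots,T_r$ be measure-preserving transformations of a probability space $(X,\mu)$ that generate a nilpotent group.
If $\mu(A)>0$, then
\[\liminf_{N\to\infty}\frac1N\sum_{p=0}^{N-1}\mu(T_1^{-p}A\cap\cdots\cap T_r^{-p}A)>0.\]
\end{theorem}

Furstenberg's correspondence argument turns this into a finite statement.

\begin{lemma}
\label{lem:finite}
Let $x_1,\ldots,x_r$ generate a nilpotent group $\Lambda$, and let $\delta>0$.
There is a finite nonempty $\Phi\subset\Lambda$ such that every $S\subset\Phi$ with $\abs S\ge\delta\abs\Phi$ contains $\{yx_1^p,\ldots,yx_r^p\}$ for some $y\in\Lambda$ and $p\ge1$.
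\end{lemma}

\begin{proof}
Nilpotent groups are amenable, so there are finite nonempty sets $\Phi_i\subset\Lambda$ with $\abs{\Phi_ix\mathbin\triangle\Phi_i}/\abs{\Phi_i}\to0$ for every $x\in\Lambda$.
Suppose that each $\Phi_i$ has a subset $S_i$ violating the assertion.
Let $\Lambda$ act on the compact metrisable space $X=\{0,1\}^\Lambda$ by $(x\xi)(h)=\xi(x^{-1}h)$.
Let $\mu_i$ be the distribution of the function $h\mapsto1_{S_i}(yh)$ for uniform $y\in\Phi_i$, and let $\mu$ be a weak limit of a subsequence.
Acting by $x$ replaces $y$ with $yx^{-1}$, so $\mu$ is invariant.
The clopen set $A=\{\xi:\xi(1)=1\}$ has $\mu(A)\ge\delta$.
Let $T_j$ be the action of $x_j^{-1}$.
For $p\ge1$, the clopen set $\bigcap_jT_j^{-p}A=\{\xi:\xi(x_j^p)=1\text{ for all }j\}$ is null for every $\mu_i$, and so for $\mu$.
This contradicts Theorem~\ref{thm:leibman} and proves Lemma~\ref{lem:finite}.
\end{proof}

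\subsection{Forcing a copy of \texorpdfstring{$F$}{F}}

A {\em $D$-bigraph} is a bigraph with at least one input, in which every output has a {\em type} in $[D]$ and every input has exactly one neighbour of each type.
For $J\subset[D]$, it is {\em $(J,\delta)$-forcing} if every set containing at least a $\delta$-fraction of the inputs induces, together with the outputs whose types lie in $J$, a graph that contains $F$.
We deal with the sets $J$ one at a time, in the spirit of the partite construction of Ne\v set\v ril and R\"odl~\cite{NR81}.

\begin{lemma}
\label{lem:step}
Let $K$ be a $D$-bigraph of girth at least $g$, let $J\subset[D]$ with $\abs J=t$, and let $\delta>0$.
There is a $(J,\delta)$-forcing $D$-bigraph $K'$ of girth at least $g$ whose inputs are partitioned into the input sets of type-preserving copies of $K$.
\end{lemma}

\begin{proof}
Let $I$ and $O$ be the sets of inputs and outputs of $K$.
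Let $(E,U)$ be the bipartition of $F$, and fix an injection $\iota\colon U\to J$.
For $h\in I$ and $u\in U$, let $w(h,u)$ be the neighbour of $h$ of type $\iota(u)$.
Let $B$ be the bigraph with inputs $I\times E$ and outputs $O$ in which $(h,e)$ is adjacent to $w(h,u)$ for each edge $eu$ of $F$.
In other words, each input of $K$ is replaced by a copy of $F$.

The girth of $B$ is at least $g$.
This is clear for cycles inside one of these copies of $F$.
Any other cycle projects, under $(h,e)\mapsto h$, to a closed walk in $K$ that visits each output at most once and visits some output between two distinct inputs.
Such a walk contains a cycle of $K$.

Apply Lemma~\ref{lem:group} to $B$, and then Lemma~\ref{lem:finite} to the generators of $\Lambda$ and $\delta$.
Let $K'$ have inputs $I\times\Phi$ and outputs $(w,yA_w)$ for $w\in O$ and $y\in\Phi$, where $(w,yA_w)$ has the type of $w$.
Join $(h,y)$ to $(w,yA_w)$ for every edge $hw$ of $K$.
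Then $K'$ is a $D$-bigraph, each fixed $y$ gives a type-preserving copy $K_y$ of $K$, and these copies partition the inputs.

Suppose that $K'$ has a cycle of length $2d<g$.
Let its inputs be $(h_s,y_s)$ for $s\in[d]$, in cyclic order with indices modulo $d$, and let the output between $(h_s,y_s)$ and $(h_{s+1},y_{s+1})$ have first coordinate $w_s$.
Then $a_s:=y_s^{-1}y_{s+1}\in A_{w_s}$ and $a_1\cdots a_d=1$.
The cycle does not lie in a single $K_y$, so some $a_s$ is nontrivial.
If $s<s'$ and $a_{s+1}=\cdots=a_{s'-1}=1$, then the $s$th and $s'$th outputs of the cycle are distinct vertices of $K_{y_{s+1}}$, so $w_s\ne w_{s'}$.
Deleting the trivial factors from $a_1\cdots a_d$ therefore contradicts Lemma~\ref{lem:group}(c).

Finally, let $S\subset I\times\Phi$ with $\abs S\ge\delta\abs I\abs\Phi$.
For some $h\in I$, at least $\delta\abs\Phi$ elements of $S$ have first coordinate $h$.
So there are $y\in\Lambda$ and $p\ge1$ with $(h,yx_{(h,e)}^p)\in S$ for all $e\in E$.
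Map $e\in E$ to this input.
Map $u\in U$ to the output $(w,yx_{(h,e)}^pA_w)$, where $w=w(h,u)$ and $e$ is a neighbour of $u$; by Lemma~\ref{lem:group}(b), the choice of $e$ does not matter.
This map preserves edges and uses only types in $J$.
It is injective on $E$ by Lemma~\ref{lem:group}(a), and on $U$ because $\iota$ is injective.
This proves Lemma~\ref{lem:step}.
\end{proof}

\begin{lemma}
\label{lem:force}
For every $D\ge1$, there is a $D$-bigraph $K$ of girth at least $g$, with input set $I$, such that $\ex(K,F)\le t\abs I$.
\end{lemma}

\begin{proof}
Let $\delta:=1/(D2^D)$.
Start from a star with one input, and apply Lemma~\ref{lem:step} once for each $t$-element set $J\subset[D]$.
By averaging over the copies that partition the inputs, each application preserves the forcing properties obtained earlier.
So the final bigraph $K$ is $(J,\delta)$-forcing for all these $J$.
Let $H$ be an $F$-free subgraph of $K$.
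For each $J$, fewer than $\delta\abs I$ inputs have neighbours in $H$ of all types in $J$.
Hence at most $2^D\delta\abs I=\abs I/D$ inputs have degree at least $t$ in $H$, and $H$ has at most $(t-1)\abs I+\abs I$ edges.
This proves Lemma~\ref{lem:force}.
\end{proof}

\subsection{Completing the gadget}

Properties \ref{K2} and \ref{K3} are compatible because of concentration of measure.
This way of using nearly antipodal points is familiar from the construction of Bollob\'as and Erd\H os~\cite{BE76}.

\begin{proof}[Proof of Theorem~\ref{thm:gadget}]
Choose $m\ge\eta^{-4}$ with $2e^{-\eta^2m/2}<\eta/8$.
Let $Y\subset\{\pm1\}^m$ have density at least $\eta/2$.
By McDiarmid's inequality~\cite{McD89}, the Hamming distance from a uniform point to $Y$ differs from its mean by at least $\eta m/2$ with probability less than $\eta/8$.
As this distance is zero with probability at least $\eta/2$, its mean is less than $\eta m/2$.
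Therefore
\begin{equation}
\label{eq:conc}
\text{a uniform point is at distance more than $\eta m$ from $Y$ with probability at most $\eta/8$.}
\end{equation}

Choose $D$ with $(1-\eta2^{-m-1})^D\le\eta/8$, and let $K^0$ be given by Lemma~\ref{lem:force}.
Let $b:=\ceil{8C2^m/\eta^2}$, let $R$ be large, and let $O:=[C]\times\{\pm1\}^m\times[R]$.
Take $bR$ disjoint copies of $K^0$, and let $I$ be the set of all their inputs.
Then $\abs I\ge bR\ge\abs O/\eta$, which is \ref{K4}.
Independently for each copy, choose a uniform {\em centre} $y\in\{\pm1\}^m$ and put $z(x):=-y$ for all its inputs $x$.
Then identify each of its outputs, independently, with a uniformly random element of $O$ whose middle coordinate is within distance $\eta m$ of $y$.
This ensures \ref{K2}.

Fix $A\subset O$ with $\abs A\ge\eta\abs O$.
Let $Y$ be the set of vectors $y'$ such that $A$ contains at least an $\eta/2$-fraction of the elements of $O$ with middle coordinate $y'$.
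Then $Y$ has density at least $\eta/2$.
If the centre of a copy is within distance $\eta m$ of $Y$, then each of its outputs lands in $A$ with probability at least $\eta2^{-m-1}$.
By \eqref{eq:conc} and the choice of $D$, a given input has no neighbour in $A$ with probability at most $\eta/4$.
The proportions of such inputs in different copies are independent.
By Hoeffding's inequality, their average exceeds $\eta/2$ with probability at most $e^{-\eta^2bR/8}\le e^{-\abs O}$.
So with probability $1-o(1)$ as $R\to\infty$, for every such $A$, at most $\eta\abs I/2$ inputs have no neighbour in $A$.

Consider the bipartite multigraph between the copies and $O$ that has one edge for each output of each copy.
Given the centres, the outputs land independently, each on any given element with probability at most $1/R$.
So the expected number of cycles of length $2r$, for $r\ge1$, is at most $(bR)^r\abs O^r(\abs{K^0}/R)^{2r}=O(1)$.
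Hence, with probability $1-o(1)$, at most $\eta bR/2$ copies lie on cycles of length less than $g$.
Fix an outcome with both properties, and obtain $K$ by deleting all edges of those copies while keeping their inputs.
Then \ref{K3} holds.

The surviving copies are embedded injectively and partition $E(K)$, so $\ex(K,F)\le t\abs I$.
A cycle of $K$ inside one copy has length at least $g$.
Any other cycle gives a closed walk of the same length in the multigraph, which uses only surviving copies, visits each element of $O$ at most once, and visits some element between two distinct copies.
This walk contains a cycle, so its length is at least $g$.
Thus \ref{K1} holds.
This proves Theorem~\ref{thm:gadget}, and with it Theorem~\ref{thm:main}.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:group}}
\label{sec:group}

We first work in a right-angled Artin group, and then pass to a nilpotent quotient by the Magnus expansion, as in Duchamp and Krob~\cite{DK92}.
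Our subgroups lie in the Bestvina--Brady kernel~\cite{BB97}, and the dilates of the cycles of $B$ correspond to the relations in its presentation by Dicks and Leary~\cite{DL99}.

\begin{proof}[Proof of Lemma~\ref{lem:group}]
Let $\Lambda^*$ be the group with a generator $x_e$ for each input $e$ of $B$, and a relation $x_ex_f=x_fx_e$ whenever $e$ and $f$ have a common neighbour.
For an output $w$, let $A_w^*$ be the abelian subgroup of all products $\prod_ex_e^{c_e}$ over the neighbours $e$ of $w$ with $\sum_ec_e=0$.
We use the standard solution of the word problem \cite{Ser89,HM95}: a word representing the identity can be reduced to the empty word by swapping consecutive letters whose generators commute by a defining relation, and deleting consecutive mutually inverse letters.

\begin{claim}
Property \textup{(c)} holds for $\Lambda^*$ and the subgroups $A_w^*$.
\end{claim}

Suppose that $a_1\cdots a_d=1$ is a counterexample with $d$ minimal.
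Spell each $a_s$ as $\prod_ex_e^{c_e}$, and call this part of the word {\em block $s$}.
Each block involves at least two generators, and contains no letter together with its inverse.
Reduce the word to the empty word, and call two letters a {\em pair} if they are deleted together.
The {\em label} of a pair is the input $e$ indexing its generator.
The two ends of a pair lie in different blocks, so $d\ge2$.
If $d=2$, then two labels are adjacent to both $w_1$ and $w_2$, which is impossible as $g>2d=4$.
So $d\ge3$ and $g>6$.

Two pairs {\em cross} if their ends alternate along the word.
In that case a letter of one was swapped with a letter of the other, so their labels have a common neighbour.
Let $\Theta$ be the graph on the pairs in which two pairs are adjacent if they cross or have ends in a common block.
Map each pair to its label, and each edge of $\Theta$ to the unique path of length $0$ or $2$ in $B$ between the two labels.

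Every induced cycle of $\Theta$ has length at most $d$.
For triangles this holds since $d\ge3$.
In a longer induced cycle, each pair meets two blocks and each block meets at most two of the pairs.
So every induced cycle maps to a closed walk of length at most $2d<g$, which is contractible in $B$.
Every cycle can be split along chords into induced cycles, so all closed walks of $\Theta$ have contractible images.
Fix a component $\Theta_0$ of $\Theta$.
Its map to $B$ lifts to the universal covering tree $\widetilde B$ of the relevant component of $B$.
If block $s$ meets a pair of $\Theta_0$, then all pairs meeting it lie in $\Theta_0$, and their lifted labels have a common neighbour $\tilde w_s$ lying over $w_s$.

Root $\widetilde B$ anywhere, and let $\tilde w$ be a vertex of greatest depth among the $\tilde w_s$.
Call block $s$ {\em deep} if $\tilde w_s=\tilde w$, and call a pair of $\Theta_0$ {\em private} if its lifted label is a child of $\tilde w$.
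Every deep block meets a private pair, because it involves two generators.
Both ends of a private pair lie in deep blocks, by the choice of $\tilde w$.
Choose a private pair $\pi$ with ends in blocks $s<s'$ such that $s'-s$ is minimal, and let $s''$ be the first deep block after $s$.
Since $w_s=w_{s''}$, we have $s+2\le s''\le s'$.
Let $W$ be the subword formed by blocks $s+1,\ldots,s''-1$.

Consider a pair with exactly one end in $W$, and let its other end lie in block $q$.
We check that it is adjacent in $\Theta$ to a private pair.
If $q\in\{s,s'',s'\}$, it shares a block with one.
If $q<s$ or $q>s'$, it crosses $\pi$.
Otherwise $s''<q<s'$.
Then a private pair meeting block $s''$ has its other end outside blocks $s,\ldots,s'$, by the minimality of $s'-s$, and our pair crosses it.

Thus our pair lies in $\Theta_0$, and its lifted label is within distance $2$ of a child of $\tilde w$.
So this label is the parent of $\tilde w$ or a proper descendant of $\tilde w$.
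It is also adjacent to $\tilde w_p$ for some block $p$ of $W$, where $\tilde w_p\ne\tilde w$ and $\tilde w_p$ is no deeper than $\tilde w$.
Hence it is the parent.
It follows that all pairs with exactly one end in $W$ have the same label.

The pairs with both ends in $W$ can be cancelled within $W$, innermost first, since every letter remaining between the ends of an innermost pair belongs to a pair crossing it.
So $W$ represents a power of a single generator.
Its exponent sum is zero, and therefore $a_{s+1}\cdots a_{s''-1}=1$.
This contradicts the minimality of $d$ and proves the claim.

\medskip
Now let $c:=g\abs B$.
Let $\mathcal R$ be the ring of integer polynomials in noncommuting variables $X_e$, modulo the following relations: $X_eX_f=X_fX_e$ whenever $e,f$ have a common neighbour; $X_e^2=0$; and all monomials of degree greater than $c$ vanish.
This ring is graded.
It has an additive basis consisting of the classes, under the permitted swaps, of those monomials of degree at most $c$ in which no sequence of swaps makes two equal variables consecutive.
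The map $x_e\mapsto1+X_e$ defines a homomorphism from $\Lambda^*$ to the units of $\mathcal R$, and it sends $x_e^p$ to $1+pX_e$ for all $p\in\mathbb Z$.
Let $\Lambda$ and $A_w$ be the images of $\Lambda^*$ and $A_w^*$.
The group $\Lambda$ is nilpotent, because it lies in $1+\mathfrak m$ for an ideal $\mathfrak m$ with $\mathfrak m^{c+1}=0$.
Properties (a) and (b) are immediate.

For (c), lift each $a_s$ to $A_{w_s}^*$.
By the claim, the product of the lifts is nontrivial in $\Lambda^*$.
Write it as $x_{e_1}^{p_1}\cdots x_{e_r}^{p_r}$ with $r$ minimal; then $1\le r\le c$ and all $p_i$ are nonzero.
The degree-$r$ part of its image is $p_1\cdots p_rX_{e_1}\cdots X_{e_r}$.
By the minimality of $r$, no sequence of swaps makes two equal variables consecutive, so this part is nonzero.
This proves Lemma~\ref{lem:group}.
\end{proof}

\section*{Declaration of AI use}

The arguments and the text of this note were produced by an AI system.

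\begin{thebibliography}{99}

\bibitem{BB97}
M.~Bestvina and N.~Brady.
Morse theory and finiteness properties of groups.
{\em Invent. Math.}, 129:445--470, 1997.

\bibitem{BE76}
B.~Bollob\'as and P.~Erd\H os.
On a Ramsey--Tur\'an type problem.
{\em J. Combin. Theory Ser. B}, 21:166--168, 1976.

\bibitem{DHY26}
J.~Davies, M.~Hatzel, and L.~Yepremyan.
Graphs with large fractional chromatic number and tiny Hall ratio.
arXiv:2612.18967, 2026.

\bibitem{Den26}
{\em A density strengthening of the girth Ramsey theorem.}
Preprint, arXiv:2612.41549.

\bibitem{DL99}
W.~Dicks and I.~J. Leary.
Presentations for subgroups of Artin groups.
{\em Proc. Amer. Math. Soc.}, 127:343--348, 1999.

\bibitem{DK92}
G.~Duchamp and D.~Krob.
The lower central series of the free partially commutative group.
{\em Semigroup Forum}, 45:385--394, 1992.

\bibitem{Erd59}
P.~Erd\H os.
Graph theory and probability.
{\em Canadian J. Math.}, 11:34--38, 1959.

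\bibitem{Erd69}
P.~Erd\H os.
Problems and results in chromatic graph theory.
In {\em Proof Techniques in Graph Theory}, pages 27--35. Academic Press, New York, 1969.

\bibitem{EH66}
P.~Erd\H os and A.~Hajnal.
On chromatic number of graphs and set-systems.
{\em Acta Math. Acad. Sci. Hungar.}, 17:61--99, 1966.

\bibitem{HE72}
C.~C. Harner and R.~C. Entringer.
Arc colorings of digraphs.
{\em J. Combin. Theory Ser. B}, 13:219--225, 1972.

\bibitem{Has01}
J.~H\aa stad.
Some optimal inapproximability results.
{\em J. ACM}, 48:798--859, 2001.

\bibitem{HM95}
S.~Hermiller and J.~Meier.
Algorithms and geometry for graph products of groups.
{\em J. Algebra}, 171:230--257, 1995.

\bibitem{Hru93}
E.~Hrushovski.
A new strongly minimal set.
{\em Ann. Pure Appl. Logic}, 62:147--166, 1993.

\bibitem{JSS26}
B.~Janzer, R.~Steiner, and B.~Sudakov.
Chromatic number and regular subgraphs.
{\em Bull. Lond. Math. Soc.}, 58(4):e70262, 2026.

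\bibitem{KK26}
J.~Kohlmeyer and L.~Kruer.
A counterexample to Erd\H os problem 108 via arc graphs.
\url{https://jenwin.io/papers/erdos108-arc-graphs.pdf}, 2026.

\bibitem{Lei98}
A.~Leibman.
Multiple recurrence theorem for measure preserving actions of a nilpotent group.
{\em Geom. Funct. Anal.}, 8:853--931, 1998.

\bibitem{McD89}
C.~McDiarmid.
On the method of bounded differences.
In {\em Surveys in Combinatorics, 1989}, pages 148--188. Cambridge University Press, 1989.

\bibitem{NR81}
J.~Ne\v set\v ril and V.~R\"odl.
Simple proof of the existence of restricted Ramsey graphs by means of a partite construction.
{\em Combinatorica}, 1:199--202, 1981.

\bibitem{NW26}
T.~Nguyen and B.~Walczak.
On the solution to the Erd\H os--Hajnal problem on high-girth high-chromatic subgraphs.
arXiv:2609.40192, 2026.

\bibitem{OD14}
R.~O'Donnell.
{\em Analysis of Boolean Functions}.
Cambridge University Press, 2014.

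\bibitem{PRS95}
L.~Pyber, V.~R\"odl, and E.~Szemer\'edi.
Dense graphs without $3$-regular subgraphs.
{\em J. Combin. Theory Ser. B}, 63:41--54, 1995.

\bibitem{RR23}
C.~Reiher and V.~R\"odl.
The girth Ramsey theorem.
arXiv:2308.15589, 2023.

\bibitem{Rod77}
V.~R\"odl.
On the chromatic number of subgraphs of a given graph.
{\em Proc. Amer. Math. Soc.}, 64:370--371, 1977.

\bibitem{Ser89}
H.~Servatius.
Automorphisms of graph groups.
{\em J. Algebra}, 126:34--60, 1989.

\bibitem{Ste26}
R.~Steiner.
Locally bipartite subgraphs via multicolor Ramsey numbers.
arXiv:2608.02522, 2026.

\end{thebibliography}

\end{document}
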